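\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SO}{SO}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\title[Stability of the marked length spectrum]{Universal stability of the marked length spectrum of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
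Let $g$ be a nonpositively curved metric on a closed surface, and let $h$ be any Riemannian metric whose marked length spectrum is at least that of $g$. We construct a map from $h$ to $g$ whose singular values have average at most one at almost every point. The squared $L^2$ distance from its differential to the rotations is at most twice the difference of the areas. This is a stable form of the Otal--Croke rigidity theorem, with a constant that depends on neither the metrics nor the genus. We deduce explicit Weil--Petersson and bi-Lipschitz estimates, and show that minimizing the extremal length of a Liouville current recovers the conformal structure in a stable way.
\end{abstract}

\maketitle

\section{Introduction}

Fix a closed oriented surface $S$ of genus at least two, with Teichm\"uller space $\T(S)$ and space of geodesic currents $\C(S)$. Hensel and Sapir \cite{HS} project the filling currents to $\T(S)$ by minimizing hyperbolic length. Their projection recovers a hyperbolic metric from its Liouville current.

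Every nonpositively curved metric $g$ also has a Liouville current $L_g$, which carries the same information as its marked length spectrum $\ell_g$. Such a metric has its own projection to $\T(S)$, its conformal class $[g]$. By the rigidity theorem of Otal \cite{Otal} and Croke \cite{Croke}, the current determines the metric, and hence $[g]$. That theorem does not say how far the metric, or even its conformal class, can move when the lengths are known only approximately.

\medskip
In this paper we answer this question with constants that are independent of the surface. For a linear map $B$ between oriented Euclidean planes, let $\|B\|_1$ be the sum of its two singular values. Let $\dist(B,\SO)$ be its Hilbert--Schmidt distance to the orientation-preserving isometries. All metrics are smooth.

\begin{theorem}\label{thm:main}
Let $g$ be a nonpositively curved metric on $S$. Let $h$ be any Riemannian metric with $\ell_h(c)\geq \ell_g(c)$ for every closed curve $c$. Then there is a Lipschitz map $f:(S,h)\to(S,g)$, homotopic to the identity, with
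\[
 \|df\|_1\leq 2 \quad\text{almost everywhere.}
\]
This map satisfies
\[
 \int_S \dist(df,\SO)^2\,dA_h\ \leq\ 2\big(\Area(h)-\Area(g)\big).
\]
\end{theorem}

There is no lower bound on the curvature or the injectivity radius of $g$, and no condition on $h$ besides the inequality of lengths. The first bound is optimal, as the case $h=g$ shows. The second is optimal up to a factor of two (Remark~\ref{rem:sharp}). If the areas are equal, then $f$ is an isometry. So we also obtain a proof of the Otal--Croke theorem, which we do not use.

The theorem controls the projection to Teichm\"uller space. We normalize the Weil--Petersson norm of a harmonic Beltrami differential by $\|\beta\|^2=\int|\beta|^2dA$, with $dA$ the hyperbolic area.

\begin{theorem}\label{thm:WP}
Let $g,h$ be as in Theorem~\ref{thm:main}, and suppose $-\kappa\leq K_g\leq0$. Then
\[
 d_{WP}([g],[h])^2\ \leq\ \kappa\,\big(\Area(h)-\Area(g)\big).
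\]
\end{theorem}

With a curvature bound on $h$ we also get a bi-Lipschitz estimate, Theorem~\ref{thm:bilip}. For two metrics with nearly equal lengths, the results read as follows. Here $\sys(g)$ is the length of a shortest essential closed curve.

\begin{cor}\label{cor:two}
There are absolute constants $c_0,C>0$ with the following property. Let $g$ and $h$ have curvature in $[-1,0]$, and suppose $e^{-\eps}\leq \ell_h/\ell_g\leq e^{\eps}$. Then
\[
 d_{WP}([g],[h])^2\leq (e^{4\eps}-1)\Area(g).
\]
If $\eps\Area(g)\leq c_0\min\{1,\sys(g)\}^6$, then there is a diffeomorphism $(S,h)\to(S,g)$, homotopic to the identity, with bi-Lipschitz constant at most
\[
 1+C\big(\eps\Area(g)\big)^{1/3}.
\]
\end{cor}

Finally, the conformal class can be found from the current by minimizing a length, as in \cite{HS}. One has to use extremal length $\EL_Y$ in place of hyperbolic length. For $Y\in\T(S)$, let $E_g(Y)$ be the least Dirichlet energy of a map $Y\to(S,g)$ homotopic to the identity.

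\begin{theorem}\label{thm:EL}
Suppose $-\kappa\leq K_g\leq 0$. For every $Y\in\T(S)$,
\[
 \tfrac12\big(E_g(Y)-\Area(g)\big)\ \leq\ \tfrac{4}{\pi^2}\EL_Y(L_g)-\Area(g)\ \leq\ E_g(Y)-\Area(g).
\]
The middle term vanishes at $Y=[g]$ and is at least $\kappa^{-1}d_{WP}(Y,[g])^2$.
\end{theorem}

Several stability results were known before. Guillarmou--Lefeuvre \cite{GL} and Guillarmou--Knieper--Lefeuvre \cite{GKL} prove H\"older estimates in all dimensions. These apply to metrics already close in a strong norm, and their constants depend on the metric. Butt \cite{Butt} shows that negatively curved surfaces of bounded geometry with nearly equal marked length spectra are nearly isometric. Her argument for surfaces is by compactness and gives no rate. Corollary~\ref{cor:two} supplies one.

The inequality $\Area(h)\geq\Area(g)$ and its equality case are due to Croke and Dairbekov \cite{CD} for two negatively curved metrics. See Katok \cite{Katok} for conformal metrics, and \cite{GLP,CS} for rigidity and area comparison on Anosov surfaces. For hyperbolic surfaces, Thurston \cite{Thurston} showed that the largest ratio of lengths is the best Lipschitz constant. In variable curvature, Gogolev and Marshall Reber \cite{GR} found pairs with $\ell_h>\ell_g$ for which no diffeomorphism contracts every vector. Theorem~\ref{thm:main} gives a substitute, in which the largest singular value is replaced by the average of the two.

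\smallskip
Theorem~\ref{thm:WP} also bears on Labourie's proposed projection by minimal surfaces, which is discussed in \cite{HS}. Suppose $\pi_1(S)$ acts on a symmetric space with translation lengths at least $\ell_g$. The induced metric of any equivariant immersed surface then satisfies our hypothesis. So all such surfaces of area at most $\Area(g)+D$ have conformal structures within Weil--Petersson distance $\sqrt{\kappa D}$ of $[g]$.

\smallskip
Our map is a barycenter, in the tradition of Douady--Earle \cite{DE}, Besson--Courtois--Gallot \cite{BCG} and Burago--Ivanov \cite{BI}. We draw the geodesics of $g$ as curves on $(S,h)$. A theorem of Schrijver \cite{Schrijver} lets us do so without crowding them anywhere. A point $y$ of the universal cover then chooses one side of each geodesic, and $f(y)$ minimizes the total distance to the chosen half-planes. By the Crofton formula, this total distance has Hessian at least $\pi/4$, \emph{whichever sides were chosen}. This is the source of the universal constants.

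\subsection{Background}
We write $\Gamma=\pi_1(S)$, and $\ell_h(c)$ for the least $h$-length in the free homotopy class of $c$. We use the following facts about currents \cite{Bon86,Bon88}. Rational multiples of primitive closed curves are dense in $\C(S)$. Geometric intersection number extends to a continuous bilinear form $i$. The space of projective currents is compact. Moreover, a current is determined by its intersection numbers with closed curves \cite{Otal}.

For every Riemannian metric $h$, the function $\ell_h$ extends continuously and homogeneously to $\C(S)$ \cite{EPS,MGT}. The \textbf{extremal length} of a current is
\[
 \EL_Y(\mu)=\sup_{[h]=Y}\frac{\ell_h(\mu)^2}{\Area(h)},
\]
where $h$ ranges over smooth metrics.

If $K_g\leq0$, the Liouville current is characterized by $i(L_g,c)=\ell_g(c)$ \cite{Otal,CFF}. If $K_g<0$, we regard currents as measures on the unoriented geodesics of $(\tilde S,g)$. On the geodesics that cross a given one at arclength $t$ and angle $\theta\in(0,\pi)$, we have
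\begin{equation}\label{eq:crofton}
 dL_g=\tfrac12\sin\theta\,d\theta\,dt.
\end{equation}
If weighted closed geodesics $a_nc_n$ converge to $L_g$, then for each continuous function $F$ on unit vectors with $F(-v)=F(v)$,
\begin{equation}\label{eq:equi}
 a_n\int_{c_n}F(\dot c_n)\ \longrightarrow\ \frac{\pi}{2}\int_S\Big(\frac1{2\pi}\int_{T^1_xS}F\,d\theta\Big)dA_g(x).
\end{equation}

\begin{rem}\label{rem:approx}
Suppose $K_g\leq 0$, and let $e^{2w}g$ be hyperbolic. For $0<t<1$, the curvature form of $g_t=e^{2tw}g$ is a convex combination of those of $g$ and $e^{2w}g$. So $g_t$ is negatively curved. As $t\to0$, its bi-Lipschitz distance to $g$ tends to zero. By the facts above, $L_{g_t}\to L_g$.
\end{rem}

For a map $f:(S,h)\to(S,g)$, let $p=|\partial f|$ and $q=|\bar\partial f|$ be the operator norms of the complex linear and antilinear parts of $df$. The singular values are $p+q$ and $|p-q|$. Writing $J$ for the Jacobian, we have
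\begin{equation}\label{eq:pq}
 \|df\|_1=2\max\{p,q\},\qquad J=p^2-q^2,\qquad \dist(df,\SO)^2=2(1-p)^2+2q^2.
\end{equation}
The energy is $E(f)=\int(p^2+q^2)\,dA_h$. If $f$ is Lipschitz and homotopic to the identity, then $\int J\,dA_h=\Area(g)$, so
\begin{equation}\label{eq:energy}
 E(f)+\Area(g)=2\int p^2\,dA_h,\qquad E(f)-\Area(g)=2\int q^2\,dA_h.
\end{equation}

\section{The barycenter map}\label{sec:bary}

In this section and the next, $-\kappa\leq K_g<0$, and $h$ is an arbitrary metric. Let $c$ be a primitive closed $g$-geodesic, and let $\G$ be the set of its lifts to $\tilde S$. An orientation of $c$ gives each $\gamma\in\G$ a positive side, equivariantly.

Let $s_\gamma$ be the signed $g$-distance to a geodesic $\gamma$. It is smooth on $\tilde S$, with $|\nabla s_\gamma|=1$. The eigenvalues of its Hessian are $0$ and the curvature $k$ of its level curve. Along a perpendicular to $\gamma$ we have $k'+k^2=-K_g$ and $k(0)=0$. Hence
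\begin{equation}\label{eq:hess}
 s_\gamma\Hess s_\gamma\geq0,\qquad \|\Hess s_\gamma\|\leq\kappa|s_\gamma|.
\end{equation}

\begin{defi}
A \textbf{wall system} for $c$ is a family of smooth functions $u_\gamma:\tilde S\to[0,1]$, $\gamma\in\G$, such that
\begin{enumerate}
 \item $u_{\alpha\gamma}(\alpha y)=u_\gamma(y)$ for all $\alpha\in\Gamma$;
 \item for some $R$, we have $u_\gamma=1$ where $s_\gamma>R$, and $u_\gamma=0$ where $s_\gamma<-R$.
\end{enumerate}
Its \textbf{density} is the function $\Theta(u)=\sum_\gamma|du_\gamma|_h$. The sum is locally finite and descends to $S$.
\end{defi}

Wall systems form a convex set, on which $\Theta$ is convex. The next proposition turns a wall system into a map.

\begin{prop}\label{prop:bary}
For every $\eps>0$ there is a neighborhood $U$ of $L_g$ in $\C(S)$ with the following property. If $ac\in U$ and $u$ is any wall system for $c$, then there is a smooth map $f:(S,h)\to(S,g)$, homotopic to the identity, with
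\[
 \|df\|_1\leq\Big(\frac4\pi+\eps\Big)\,a\,\Theta(u)\quad\text{everywhere.}
\]
\end{prop}

We first fix some cutoffs. Let $\chi\geq0$ be smooth, even, supported in $(-1,1)$, and of integral one. For $\delta>0$, define $\varphi$ by
\[
 \varphi''(s)=\delta^{-1}\chi(s/\delta),\qquad \varphi(s)=0\ \text{ for }s\leq-\delta.
\]
Then $0\leq\varphi'\leq1$, and $\varphi(s)=s$ for $s\geq\delta$. Let $\psi:\R\to[0,1]$ be continuous, even, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. For a geodesic $\gamma$ and a unit vector $v$ at $x\in\tilde S$, set
\[
 F_\delta(v,\gamma)=\varphi''(s_\gamma(x))\,ds_\gamma(v)^2-\kappa\delta\,\psi(s_\gamma(x)/\delta).
\]
This does not depend on which side of $\gamma$ is positive.

\begin{lem}\label{lem:crofton}
For every $\lambda<\pi/4$ there are $\delta>0$ and a neighborhood $U$ of $L_g$ such that
\[
 \int F_\delta(v,\gamma)\,d\mu(\gamma)\geq\lambda
\]
for all $\mu\in U$ and all unit vectors $v$.
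\end{lem}
\begin{proof}
Consider $\mu=L_g$ first. The geodesics passing within distance $1$ of $x$ have uniformly bounded measure. So the second term of $F_\delta$ contributes $O(\delta)$.

The first term is nonnegative. Fix $\eta>0$, and integrate it only over the geodesics crossing $t\mapsto\exp_x(tv)$ at an angle $\theta\in[\eta,\pi-\eta]$, with $|t|\leq\delta/\sin\eta$. For these, \eqref{eq:hess} gives
\[
 |s_\gamma(x)|=|t|\sin\theta+O(\delta^2),\qquad |ds_\gamma(v)|=\sin\theta+O(\delta),
\]
with constants depending only on $\eta$ and $\kappa$. In particular $\varphi''(s_\gamma(x))=\varphi''(t\sin\theta)+O(1)$. By \eqref{eq:crofton}, their contribution is
\[
 \frac12\int_\eta^{\pi-\eta}\!\!\int_\R\varphi''(t\sin\theta)\sin^3\theta\,dt\,d\theta+O(\delta)
 =\frac12\int_\eta^{\pi-\eta}\sin^2\theta\,d\theta+O(\delta).
\]
Choose $\eta$ and then $\delta$ small. We get $\inf_v\int F_\delta\,dL_g>\lambda$.

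By invariance, it is enough to consider $v$ in a compact set. There the functions $F_\delta(v,\cdot)$ form a compact family of continuous functions with a common compact support. So their integrals converge uniformly as $\mu\to L_g$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bary}]
Let $\lambda=(4/\pi+\eps)^{-1}$, and take $\delta$ and $U$ from Lemma~\ref{lem:crofton}. For $x,y\in\tilde S$, define
\[
 Q(x,y)=a\sum_{\gamma\in\G}\Big(\varphi(s_\gamma(x))-u_\gamma(y)\,s_\gamma(x)\Big).
\]
The term for $\gamma$ vanishes unless $\gamma$ comes within $R+\delta$ of the segment $[x,y]$. So the sum is locally finite, and $Q$ is smooth and $\Gamma$-invariant.

The Hessian in $x$ of the term for $\gamma$ is
\[
 \varphi''(s_\gamma)\,ds_\gamma^2+\big(\varphi'(s_\gamma)-u_\gamma(y)\big)\Hess s_\gamma.
\]
If $s_\gamma\geq\delta$, the coefficient of $\Hess s_\gamma$ is $1-u_\gamma(y)\geq0$. If $s_\gamma\leq-\delta$, it is $-u_\gamma(y)\leq0$. In both cases the second summand is nonnegative, by \eqref{eq:hess}. If $|s_\gamma|<\delta$, it is at least $-\kappa\delta$. Therefore, for each unit vector $v$,
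\[
 \Hess_xQ(v,v)\ \geq\ a\sum_{\gamma\in\G}F_\delta(v,\gamma)\ \geq\ \lambda.
\]

It follows that $Q(\cdot,y)$ has a unique minimum $f(y)$. The map $f$ is smooth by the implicit function theorem. It commutes with $\Gamma$, so it descends to a map of $S$ homotopic to the identity. Differentiating $\nabla_xQ(f(y),y)=0$ gives
\[
 df=(\Hess_xQ)^{-1}\circ\Big(a\sum_{\gamma\in\G}\nabla s_\gamma(f(y))\otimes du_\gamma(y)\Big).
\]
The term for $\gamma$ has rank at most one, and its norm $\|\cdot\|_1$ is $|du_\gamma|_h$. The operator norm of $(\Hess_xQ)^{-1}$ is at most $1/\lambda$. The triangle inequality for $\|\cdot\|_1$ finishes the proof.
\end{proof}

\section{Wall systems of small density}

We now build wall systems from curves drawn on $(S,h)$. The curves we use are closed walks in finite embedded graphs with smooth edges. For such a walk $c'$, let $m_{c'}$ be its $h$-length measure on $S$, counted with multiplicity.

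We need a smoothing operator. Fix $\eps>0$ and vector fields $V_1,\dots,V_n$ that span every tangent space of $S$. For $\omega\in\R^n$, let $\Phi_\omega$ be the time-one map of $\sum\omega_jV_j$, on $S$ or on $\tilde S$. Choose a smooth, even probability measure $d\omega$ supported close enough to $0$ that on its support each $\Phi_\omega$ is $(1+\eps)$-bi-Lipschitz for $h$, and each map $\omega\mapsto\Phi_\omega(z)$ is a submersion. Then the law of $\Phi_\omega(z)$ has a density $k(z,y)$ with respect to $dA_h(y)$, smooth in both variables. For a finite measure $m$ on $S$, put
\[
 Mm(y)=\int k(z,y)\,dm(z).
\]
This is the density of $\int(\Phi_\omega)_*m\,d\omega$. The operator $M$ is positive and preserves total mass, and $M(dA_h)\leq(1+\eps)^2$. It turns weak convergence into uniform convergence.

\begin{lem}\label{lem:walls}
If the closed walk $c'$ is homotopic to $c$, then there is a wall system for $c$ with $\Theta(u)\leq(1+\eps)Mm_{c'}$.
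\end{lem}
\begin{proof}
Lift a homotopy from $c$ to $c'$. This assigns to each $\gamma\in\G$, equivariantly, a lift $\gamma'$ of $c'$. The lifted homotopy stays within a fixed distance $R_0$ of $\gamma$.

For $y\notin\gamma'$, take a generic path from $y$ to $\{s_\gamma>R_0\}$. Set $v_\gamma(y)=1$ if it crosses $\gamma'$ an even number of times, and $v_\gamma(y)=0$ otherwise. This is well defined, as $\gamma'$ is a proper path in the plane. We have $v_\gamma=1$ on $\{s_\gamma>R_0\}$ and $v_\gamma=0$ on $\{s_\gamma<-R_0\}$. Thus the smooth functions
\[
 u_\gamma=\int v_\gamma\circ\Phi_\omega\,d\omega
\]
form a wall system.

The function $v_\gamma\circ\Phi_\omega$ takes the values $0$ and $1$, and is locally constant off $\Phi_{-\omega}(\gamma')$. So its total variation measure is at most the length measure of that curve. The sum of these measures over $\gamma$ is at most the lift of $(1+\eps)(\Phi_{-\omega})_*m_{c'}$. Now integrate over $\omega$.
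\end{proof}

To spread the curves evenly, we use the following case of Schrijver's homotopic circulation theorem.

\begin{theorem}[Schrijver \cite{Schrijver}]\label{thm:schrijver}
Let $G$ be a finite graph embedded in $S$, with nonnegative rational capacities on its edges. Let $c$ be homotopic to a closed walk in $G$, and let $a>0$ be rational. Suppose that for every closed curve $b$ avoiding the vertices, the total capacity crossed by $b$, with multiplicity, is at least $a\,i(c,b)$.

Then there are finitely many closed walks $c_j$ homotopic to $c$, and weights $a_j\geq0$ with $\sum a_j=a$, such that $\sum a_jc_j$ traverses each edge with total weight at most its capacity.
\end{theorem}

\begin{prop}\label{prop:route}
Suppose $a>0$ is rational and $a\,i(c,b)\leq\ell_h(b)$ for all closed curves $b$. Then for every $\eps'>0$ there is a wall system for $c$ with $a\,\Theta(u)\leq\pi/2+\eps'$ everywhere.
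\end{prop}
\begin{proof}
All measurements in this proof use $h$. Fix a small $\eps>0$, and let $M$ be as above. Our graph will be a union of small circles.

For $r>0$ and $x,y\in S$, let $W(x,y)$ be the open set of points $z$ for which one of $d(z,x)$, $d(z,y)$ is less than $r$ and the other is greater than $r$. In the Euclidean plane, if $d(x,y)=\eta$, its area is $4r\eta(1+o(1))$ as $\eta/r\to0$. So by first choosing $\eta/r$ small, and then $r$ small, we can arrange that
\begin{itemize}
 \item $\Area W(x,y)\geq(1-\eps/4)\,4r\eta$ whenever $d(x,y)=\eta$;
 \item $r$ is less than the injectivity radius, and circles of radius $r$ have length at most $(1+\eps)2\pi r$;
 \item $(1+\eps/4)(\ell_h(b)-\eta)\geq\ell_h(b)$ for every essential closed curve $b$.
\end{itemize}

For each $N$, choose $N$ points so that these sets equidistribute for area as $N\to\infty$, and so that the circles of radius $r$ around them are in general position. Let $G_N$ be the union of the circles. Give every edge the same rational capacity $t_N$, where
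\[
 Nt_N\to(1+\eps)\frac{\Area(h)}{4r}.
\]
If necessary, add vertices, and add edges of capacity zero so that $c$ is homotopic to a closed walk.

We check the hypothesis of Theorem~\ref{thm:schrijver}. Suppose $d(x,y)=\eta$. A path from $x$ to $y$ meets, in its interior, every circle centered in $W(x,y)$. The set of such pairs $(x,y)$ is compact. So for large $N$, equidistribution shows that every such path crosses capacity at least $(1+\eps/4)\eta$.

Now let $b$ be an essential closed curve. Starting anywhere on $b$, mark a new point each time $b$ first reaches distance $\eta$ from the previous mark. This cuts $b$ into $l$ arcs with endpoints at distance $\eta$, and one remaining arc. Each arc lies in the closed $\eta$-ball around its initial point, so $\ell_h(b)\leq(l+1)\eta$. Thus $b$ crosses capacity at least
\[
 (1+\eps/4)\,l\eta\ \geq\ (1+\eps/4)(\ell_h(b)-\eta)\ \geq\ \ell_h(b)\ \geq\ a\,i(c,b).
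\]

Theorem~\ref{thm:schrijver} now gives walks $c_j$ and weights $a_j$ with $\sum a_jm_{c_j}\leq m_N$, where $m_N$ is $t_N$ times the length measure of the circles. Apply Lemma~\ref{lem:walls} to each $c_j$, and average the results with weights $a_j/a$. We obtain a wall system with
\[
 a\,\Theta(u)\leq(1+\eps)Mm_N.
\]
As $N\to\infty$, the measures $m_N$ converge weakly. By the coarea formula and the symmetry of distance, the limit has density
\[
 \frac{1+\eps}{4r}\,\operatorname{length}\big(\partial B(y,r)\big)\leq(1+\eps)^2\frac\pi2
\]
at $y$. Hence $a\,\Theta(u)\leq(1+\eps)^6\pi/2$ for large $N$. Since $\eps$ was arbitrary, we are done.
\end{proof}

\section{Stability}

We can now prove the main theorem. The constants $4/\pi$ and $\pi/2$ from the last two sections multiply to $2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume first that $K_g<0$. Choose primitive closed geodesics $c_n$ and rational weights with $a_nc_n\to L_g$. By compactness of the space of projective currents, $a_ni(c_n,b)/\ell_g(b)\to1$ uniformly in $b$. After multiplying the weights by rational factors tending to $1$, we may assume
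\[
 a_ni(c_n,b)\leq\ell_g(b)\leq\ell_h(b)\quad\text{for all }b.
\]
Propositions~\ref{prop:route} and~\ref{prop:bary} then give smooth maps $f_n$, homotopic to the identity, with $\sup\|df_n\|_1\leq2+o(1)$.

If only $K_g\leq0$, apply this to the metrics $g_t$ of Remark~\ref{rem:approx}, rescaled by factors tending to $1$ so that $g_t\leq g$. Letting $t\to0$, we again get such maps $f_n$ into $(S,g)$.

The $f_n$ are uniformly Lipschitz. So a subsequence converges uniformly to a Lipschitz map $f$ homotopic to the identity. In charts, the differentials converge weak-$*$ in $L^\infty$. The norm $\|\cdot\|_1$ is convex and varies continuously with the base points, so $\|df\|_1\leq2$ almost everywhere.

By \eqref{eq:pq} we have $p\leq1$, and hence $(1-p)^2\leq1-p^2$. This gives
\[
 \dist(df,\SO)^2\leq2(1-p^2+q^2)=2(1-J).
\]
Integrating proves the second statement.
\end{proof}

\begin{rem}\label{rem:sharp}
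If the areas agree, then $q=0$ and $p=1$ almost everywhere. By Weyl's lemma $f$ is holomorphic. It has degree one, so it is an isometry.

Every linear map satisfies $\dist(df,\SO)^2=1-2J+(2p-1)^2$. So every Lipschitz map homotopic to the identity has $\int\dist(df,\SO)^2\geq\Area(h)-2\Area(g)$. Taking $h$ to be a large multiple of $g$, we see that the constant in the integral estimate cannot be smaller than $1$.
\end{rem}

\section{Projection onto Teichm\"uller space}

In this section $-\kappa\leq K_g\leq0$. For each $Y\in\T(S)$, the energy $E_g(Y)$ is attained by a harmonic map \cite{ES}, which is an orientation-preserving diffeomorphism \cite{SY78}. The function $E_g$ is continuous and proper on $\T(S)$ \cite{SY79}. By \eqref{eq:energy}, $E_g(Y)\geq\Area(g)$, with equality exactly when $Y=[g]$.

We first compare energy with distance. The formulas used here are standard in the harmonic map approach to Teichm\"uller theory \cite{Wolf}.

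\begin{lem}\label{lem:WP}
For all $Y\in\T(S)$, we have $d_{WP}(Y,[g])^2\leq\frac\kappa2\big(E_g(Y)-\Area(g)\big)$.
\end{lem}
\begin{proof}
Write $F=E_g-\Area(g)$. Take $Z\neq[g]$, with hyperbolic metric $\sigma|dz|^2$. Let $p,q,J$ refer to the harmonic diffeomorphism $w:Z\to(S,g)$. The Bochner formula reads
\[
 \Delta\log p^2=-2(K_g\circ w)\,J-2.
\]
Since $0<J\leq p^2$, evaluating at a minimum of $p$ shows that $p^2\geq1/\kappa$ everywhere. The Hopf differential $\phi$ of $w$ has $|\phi|=\sigma pq$. So by \eqref{eq:energy},
\[
 \|\phi\|^2:=\int p^2q^2\,dA\geq\frac{F(Z)}{2\kappa}.
\]

Let $\beta=\bar\phi/(\sigma\|\phi\|)$, a harmonic Beltrami differential of norm one, and let $Z_t$ be the conformal structure defined by $t\beta$. The energy of the same map $w$ with respect to $Z_t$ is $E_g(Z)-4t\|\phi\|+O(t^2)$. Therefore, for small $t>0$,
\begin{equation}\label{eq:descent}
 \sqrt{F(Z_t)}\leq\sqrt{F(Z)}-t\sqrt{2/\kappa}+O(t^2),\qquad d_{WP}(Z,Z_t)\leq t+o(t).
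\end{equation}

Fix $0<\lambda<\sqrt{2/\kappa}$. By properness, $\sqrt{F(Z)}+\lambda\,d_{WP}(Y,Z)$ attains a minimum in $Z$. By \eqref{eq:descent}, the minimum can only be at $[g]$. Comparing with the value at $Z=Y$ gives $\lambda\,d_{WP}(Y,[g])\leq\sqrt{F(Y)}$. Now let $\lambda\to\sqrt{2/\kappa}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:WP}]
The map of Theorem~\ref{thm:main} has $p\leq1$. By \eqref{eq:energy},
\[
 E_g([h])-\Area(g)\leq2\big(\Area(h)-\Area(g)\big).
\]
Apply Lemma~\ref{lem:WP}.
\end{proof}

To treat extremal length, we estimate the length of $L_g$ in an arbitrary metric. No inequality between length spectra is assumed here.

\begin{prop}\label{prop:length}
Let $h$ be any metric, and let $w:(S,h)\to(S,g)$ be a diffeomorphism homotopic to the identity. Then
\[
 \frac\pi4\inf_f\int_S\|df\|_1\,dA_h\ \leq\ \ell_h(L_g)\ \leq\ \frac\pi2\sqrt{E(w)\Area(h)},
\]
where $f:(S,h)\to(S,g)$ ranges over smooth maps homotopic to the identity.
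\end{prop}
\begin{proof}
All three quantities are continuous along the approximation in Remark~\ref{rem:approx}. So assume $K_g<0$, and let $a_nc_n\to L_g$ as before.

Apply Lemma~\ref{lem:walls} to a shortest $h$-geodesic homotopic to $c_n$, and then apply Proposition~\ref{prop:bary}. For large $n$ we get a map with
\[
 \int\|df\|_1\,dA_h\leq(4/\pi+\eps)(1+\eps)\,a_n\ell_h(c_n).
\]
Letting $n\to\infty$ and $\eps\to0$ gives the first inequality.

For the second, bound $\ell_h(c_n)$ by the $h$-length of $w^{-1}(c_n)$. Let $\sigma_1,\sigma_2$ be the singular values of $dw$. By \eqref{eq:equi} and Cauchy--Schwarz on each unit circle,
\[
 \ell_h(L_g)\leq\frac\pi2\int\sqrt{\frac{\sigma_1^{-2}+\sigma_2^{-2}}2}\ \sigma_1\sigma_2\,dA_h
 =\frac\pi2\int\sqrt{\frac{\sigma_1^{2}+\sigma_2^{2}}2}\,dA_h.
\]
One more application of Cauchy--Schwarz finishes the proof.
\end{proof}

We also need the convexity of $\|df\|_1$; compare Bonsante--Mondello--Schlenker \cite{BMS}, who study the integral of this norm for hyperbolic targets.

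\begin{lem}\label{lem:convex}
If $f_t$ is a geodesic homotopy of smooth maps into $(S,g)$, then $t\mapsto\|df_t(y)\|_1$ is convex for every $y$.
\end{lem}
\begin{proof}
Write $df_t(y)$ as a matrix $B(t)$, using a parallel frame along $t\mapsto f_t(y)$. The Jacobi equation says $B''=R(t)B$, with $R(t)$ symmetric and nonnegative. Fix $t_0$, and write $B(t_0)=PO$ with $P\geq0$ and $O$ orthogonal. The function $\tr(B(t)O^{T})$ is at most $\|B(t)\|_1$, with equality at $t_0$. Its second derivative there is $\tr(R(t_0)P)\geq0$. A continuous function with such a lower support function at every point is convex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EL}]
Let $w:Y\to(S,g)$ be the harmonic diffeomorphism. The upper bound follows at once from Proposition~\ref{prop:length}.

For the lower bound, let $h$ be the metric in the class $Y$ for which $|\partial w|\equiv1$. Then $\|dw\|_1\equiv2$, and \eqref{eq:energy} gives
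\[
 \Area(h)=\tfrac12\big(E_g(Y)+\Area(g)\big).
\]
Let $f$ be smooth and homotopic to the identity, and let $f_t$ be the geodesic homotopy from $w$ to $f$. By Lemma~\ref{lem:convex}, \eqref{eq:pq} and \eqref{eq:energy},
\[
 \int\big(2(1-t)+t\|df\|_1\big)^2dA_h\geq\int\|df_t\|_1^2\,dA_h\geq2\big(E(f_t)+\Area(g)\big)\geq4\Area(h).
\]
Equality holds at $t=0$. Differentiating the left side there gives $\int\|df\|_1\,dA_h\geq2\Area(h)$. So $\ell_h(L_g)\geq\frac\pi2\Area(h)$ by Proposition~\ref{prop:length}, and
\[
 \tfrac4{\pi^2}\EL_Y(L_g)\geq\Area(h)=\tfrac12\big(E_g(Y)+\Area(g)\big).
\]
This is the lower bound. The last sentence of the theorem follows from the two bounds and Lemma~\ref{lem:WP}.
\end{proof}

\section{Bi-Lipschitz bounds}

When both curvatures are bounded, the map of Theorem~\ref{thm:main} can be smoothed to a diffeomorphism.

\begin{theorem}\label{thm:bilip}
There are absolute constants $c_0,C>0$ with the following property. Let $g,h$ be as in Theorem~\ref{thm:main}, with $|K_g|,|K_h|\leq1$. Suppose the injectivity radius of $h$ is at least $\iota\in(0,1]$, and
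\[
 D:=\Area(h)-\Area(g)\leq c_0\,\iota^6.
\]
Then there is a $(1+CD^{1/3})$-bi-Lipschitz diffeomorphism $(S,h)\to(S,g)$ homotopic to the identity.
\end{theorem}

We use Karcher's smoothing by centers of mass \cite{Karcher}, together with the rigidity estimate of Friesecke, James and M\"uller \cite[Theorem 3.1]{FJM}. The latter says that if $B$ is a Euclidean disk and $\Psi\in W^{1,2}(B,\R^2)$, then there is a single rotation $O$ with
\[
 \|d\Psi-O\|_{L^2(B)}\leq C\,\|\dist(d\Psi,\SO)\|_{L^2(B)}.
\]
By scaling, the constant is the same for all disks.

\begin{proof}
By Remark~\ref{rem:sharp} we may assume $D>0$. Put $r=D^{1/6}<\iota$. All implied constants below are absolute. Lift the map $f$ of Theorem~\ref{thm:main} to a map of $\tilde S$ commuting with $\Gamma$. It is $2$-Lipschitz.

Fix a cutoff $\chi$ as in Section~\ref{sec:bary} that is constant near $0$. Let $F(y)$ be the point $x$ that minimizes
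\[
 \frac12\int_{\tilde S}\chi\big(d_h(y,z)/r\big)\,d_g(x,f(z))^2\,dA_h(z).
\]
As $K_g\leq0$, this function is smooth and uniformly convex in $x$. So $F$ is well defined and smooth, and it commutes with $\Gamma$.

Fix $y$, and let $x=F(y)$. The set $f(B(y,r))$ lies in the closed $2r$-ball around $f(y)$. That ball is convex, so it contains $x$. On the disk $B\subset T_y\tilde S$ of radius $r$, the map
\[
 \Psi=\exp_x^{-1}\circ f\circ\exp_y
\]
therefore satisfies $|\Psi|\leq4r$. By the curvature bounds, the differentials of both exponential maps are within $O(r^2)$ of isometries on the relevant disks. In particular, the area density on $B$ is $j=1+O(r^2)$, and $\dist(d\Psi,\SO)\leq\dist(df,\SO)+O(r^2)$. Since $B(y,r)$ embeds in $S$, Theorem~\ref{thm:main} and the rigidity estimate give a rotation $O$ with
\[
 \|d\Psi-O\|_{L^2(B)}\leq C(\sqrt D+r^3)=2Cr^3.
\]
So the mean of $|d\Psi-O|$ over $B$ is $O(r^2)$.

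Let $W(\xi)=\chi(|\xi|/r)$, so that $\int_BW$ is a fixed multiple of $r^2$. Differentiate the critical point equation for $F(y)$ in a unit direction $v$. By the first variation of distance, we get
\[
 H\,dF(v)=-\int_B(\partial_vW)\,\Psi\,j\,d\xi,
\]
where $H$ is the Hessian at $x$ of the function being minimized. By Hessian comparison, $H=(\int_BW)(\mathrm{Id}+O(r^2))$. Replacing $j$ by $1$ changes the right side by $O(r^4)$. After this replacement, integration by parts turns it into $\int_BW\,\partial_v\Psi$. Hence
\[
 |dF(y)-O|\leq Cr^2=CD^{1/3}.
\]
If $c_0$ is small, $F$ descends to a local diffeomorphism of $S$. It is homotopic to the identity, so it is a diffeomorphism, and it has the stated bi-Lipschitz constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
Theorem~\ref{thm:main}, applied with target $h$ and domain $e^{2\eps}g$, shows that $\Area(h)\leq e^{2\eps}\Area(g)$. So the metric $h'=e^{2\eps}h$ satisfies
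\[
 \ell_{h'}\geq\ell_g,\qquad \Area(h')-\Area(g)\leq(e^{4\eps}-1)\Area(g).
\]
Its curvature lies in $[-1,0]$, and its injectivity radius is $\sys(h')/2\geq\sys(g)/2$. Apply Theorems~\ref{thm:WP} and~\ref{thm:bilip} to $g$ and $h'$. Passing from $h'$ back to $h$ costs a factor $e^\eps$. This is absorbed into the constant, because $\Area(g)\geq4\pi$ by Gauss--Bonnet.
\end{proof}

\section{Beyond nonpositive curvature}

Our construction depends on the sign in \eqref{eq:hess}, so it does not apply when $g$ has some positive curvature. Rigidity itself is known for Anosov surfaces \cite{GLP}, which suggests the following.

\begin{ques}
Does the integral estimate of Theorem~\ref{thm:main} hold, with some universal constant, whenever $g$ has no conjugate points?
\end{ques}

Theorem~\ref{thm:EL} gives a projection to $\T(S)$ only on Liouville currents of nonpositively curved metrics, whereas the projection of \cite{HS} is defined on all filling currents.

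\begin{ques}
Does the extremal length of every filling current have a unique minimum on $\T(S)$?
\end{ques}

\end{document}
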